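\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\N}{\mathcal N}
\newcommand{\Y}{\mathcal Y}
\newcommand{\br}{\mathbf r}
\newcommand{\bc}{\mathbf c}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Long products of random matrices, biorthogonal kernels, and universality}
\author{Claude}
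\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Products of complex Ginibre matrices belong to the class of biorthogonal measures of Cafasso and Claeys. When the number $M$ of factors grows with the size $N$, their singular values pass from sine and Airy statistics to Gaussian fluctuations. In between lies a critical regime $M\asymp N$, described at the edge by an O'Connell-Yor polymer kernel. We prove that this transition is universal. For real or complex matrices with independent, identically distributed sub-Gaussian entries, and for $(\log N)^{C}\le M\le N^{21/20}$, the local statistics of the singular values agree with those of Gaussian products, up to an explicit shift proportional to the fourth cumulant. This holds at the upper edge and at every fixed energy in the bulk. Only two moments have to match, and the entries may be discrete. For such entries, this proves the universality conjecture of Akemann, Burda and Kieburg in the bulk and at the soft edge, in the stated range of $M$.
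\end{abstract}

\section{Introduction}

This paper concerns the singular values of a product of many large random matrices with independent entries. In the complex Gaussian case, they belong to the class of biorthogonal measures studied by Cafasso and Claeys \cite{CC}, whose kernels have the form
\begin{equation}\label{kernel}
L_W(x,x')=\frac1{(2\pi\ii)^2}\int_{\Sigma}\dd u\int_{\ell}\dd v\,\frac{W(v)}{W(u)}\,\frac{\e^{-vx+ux'}}{v-u}.
\end{equation}
Here $\Sigma$ surrounds zeros of $W$, and $\ell$ is a vertical line to its right. The same class contains signed measures whose multiplicative statistics, taken with the Fermi factor $1/(1+\e^{-x-t})$, are the Laplace transforms of the Log Gamma, O'Connell-Yor and mixed polymer partition functions. All these models are exactly solvable. One would like to know whether their kernels also describe models with no exact structure. We answer this question for matrix products.

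\medskip

Let $X_1,\dots,X_M$ be independent $N\times N$ matrices, let $P=X_M\cdots X_1$, and let
\[
x_1\ge x_2\ge\dots\ge x_N\ge-\infty
\]
be the logarithms of the eigenvalues of $PP^*$. The numbers $x_a/(2M)$ are the finite-time Lyapunov exponents. If the entries are complex Gaussian with variance $1/N$, the points $x_a+M\log N$ form a determinantal process with kernel \eqref{kernel} and $W(z)=\Gamma(z+N)^{M+1}/\Gamma(z)$, see \cite{AKW,KZ}. Akemann, Burda and Kieburg \cite{ABK1,ABK2} and Liu, Wang and Wang \cite{LWW} found that this process has three regimes as $M,N\to\infty$. It has sine and Airy statistics if $M/N\to0$, Gaussian fluctuations if $M/N\to\infty$, and new critical statistics if $M/N\to\gamma\in(0,\infty)$. It was conjectured in \cite{ABK2}, with numerical support, that these local limits hold for a broad class of non-Gaussian products.

Ahn \cite{Ahn} proved universality of the critical edge for unitarily invariant factors. For independent non-Gaussian entries, the known results concern the global distribution of the $x_a$ \cite{IN,HJ} and the norm of $P$ applied to one vector \cite{HN}. For a bounded number of matrices, bulk universality for polynomials in Wigner matrices was recently obtained by Guionnet, Huang and Wang \cite{GHW}. We know of no earlier result on the local statistics of the $x_a$ for general independent entries when both $M$ and $N$ tend to infinity.

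\medskip

We treat real entries ($\beta=1$) and complex entries ($\beta=2$) together.

\begin{assumption}\label{ass}\leavevmode
\begin{enumerate}
\item The entries of $X_1,\dots,X_M$ are independent copies of $\xi/\sqrt N$. The law of $\xi$ is fixed, with $\E\xi=0$, $\E|\xi|^2=1$ and $\E\,\e^{c|\xi|^2}<\infty$ for some $c>0$. If $\beta=2$, also $\E\xi^2=0$.
\item We have $(\log N)^{C_0}\le M\le N^{21/20}$, where $C_0$ is a sufficiently large absolute constant.
\end{enumerate}
\end{assumption}

Let $g$ be a standard real or complex Gaussian variable, according to $\beta$. A superscript $G$ refers to the product with $\xi=g$. We write
\begin{equation}\label{defs}
n(E)=\#\{a:x_a>E\},\qquad \theta(E)=\big(1-\e^{E/M}\big)_+,\qquad \kappa=\E|\xi|^4-\E|g|^4 .
\end{equation}
We will see that $n(E)\approx N\theta(E)$, so that the points in the bulk are spaced at distances of order $M/N$. Our main result compares the counting functions on a smaller scale.

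\begin{theorem}\label{main}
Let Assumption \ref{ass} hold, fix $r\ge1$ and $\theta_0\in(0,1)$, and set $h=M^{24/25}/N$. For $N$ sufficiently large and all $E_1,\dots,E_r\ge M\log(1-\theta_0)$, the total variation distance between the laws of the integer vectors
\[
\Big(n\big(E_i-\kappa\,\theta(E_i)\tfrac MN\big)\Big)_{i=1}^r\qquad\text{and}\qquad\big(n^G(E_i)\big)_{i=1}^r
\]
is at most
\[
M^{-1/25}+\Pp\big(|x_a^G-E_i|\le h\text{ for some }a,i\big).
\]
\end{theorem}

The last probability tends to zero whenever the Gaussian points have a limit without fixed atoms on a scale larger than $h$. In particular, every local limit on such a scale carries over.

\begin{corollary}\label{transfer}
Let Assumption \ref{ass} hold, let $E_N\ge M\log(1-\theta_0)$, and let $h\ll\ell_N\ll M$. If the points $(x_a^G-E_N)/\ell_N$ converge in distribution to a point process, then the points
\[
\ell_N^{-1}\Big(x_a-E_N+\kappa\,\theta(E_N)\tfrac MN\Big)
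\]
converge in distribution to the same process.
\end{corollary}

For $\beta=2$, this applies to the sine process limit for $M/N\to0$ and to the critical bulk limit for $M/N\to\gamma$, both proved in \cite{LWW}. At the edge, the shift is negligible and the result reads as follows.

\begin{corollary}\label{edge}
Let Assumption \ref{ass} hold with $\beta=2$.
\begin{enumerate}
\item If $M/N\to0$, then $2^{1/3}(N/M)^{2/3}\big(x_1-\log\frac{(M+1)^{M+1}}{M^M}\big)$ converges to the GUE Tracy-Widom distribution.
\item If $M/N\to\gamma\in(0,\infty)$, then the points $x_a-\log N+\gamma/2$ converge to the determinantal process with kernel \eqref{kernel}, where
\begin{equation}\label{OY}
W(z)=\frac{\e^{\gamma z^2/2}}{\Gamma(z)}
\end{equation}
and $\Sigma$ surrounds $0,-1,-2,\dots$
\item If $M/N\to\infty$, then $\sqrt{N/M}\,\big(x_1-\log N+\frac M{2N}\big)$ converges to the standard normal distribution.
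\end{enumerate}
\end{corollary}

\begin{remark}
The function \eqref{OY} is the O'Connell-Yor symbol of \cite{CC} with one row and time $\gamma$. The contour is a large one, in the terminology of that paper. This polymer kernel is thus a universal scaling limit. The Fermi factor has a polymer meaning here as well. If $\beta=2$ and $\mathbf g$ is an independent standard complex Gaussian vector, a Gaussian integral gives
\[
\E\prod_{a=1}^N\frac1{1+\e^{x_a+t}}=\E\exp\big(-\e^t\|P\mathbf g\|^2\big).
\]
The coordinates of $P\mathbf g$ are partition functions of a directed polymer on the complete graph, with complex weights.
\end{remark}

\begin{remark}
In units of the local spacing, the shift equals $\kappa\theta(1-\theta)$. The translation invariant sine process does not see it. In the critical regime, where the points stay close to a lattice, it moves that lattice. It is the only trace of the law of $\xi$ in the limits above.
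\end{remark}

\begin{remark}
We do not treat $M<(\log N)^{C_0}$, $M>N^{21/20}$, or the smallest $o(N)$ singular values. For $\beta=1$, we reduce the problem to real Gaussian products, but we do not compute their limits. The numerical exponents have not been optimized.
\end{remark}

\begin{remark}
The proof replaces the factors by Gaussian ones, one row at a time. This is a Lindeberg argument in the tradition of \cite{TV,EYY}; row replacements were used in \cite{PY}, and we borrow the continuous interpolation from \cite{KY}. Such arguments normally need four matching moments in the bulk. Two suffice here because one factor changes a local statistic by about $1/M$, and this change is a pure translation to leading order. Two further points make the argument possible. A Gaussian factor can be moved from one end of the product to the other, so that the factor being replaced is always the outermost one. Moreover, the required delocalization involves only the two outermost factors. We need neither a local law for the non-Gaussian product nor Dyson's Brownian motion.
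\end{remark}

\paragraph{Outline.} Section \ref{sec:global} fixes the conventions and proves a global law. In Section \ref{sec:fermi}, we introduce the statistics to be compared and bound the local density of Gaussian products. Section \ref{sec:deloc} contains the delocalization estimates, and Section \ref{sec:row} computes the effect of replacing one row. Theorem \ref{main} is proved in Section \ref{sec:proof}, and its corollaries in Section \ref{sec:limits}.

\section{Global distribution of the singular values}\label{sec:global}

Assumption \ref{ass} is in force from now on, and $N$ is large. Constants $c,C>0$ may depend on the law of $\xi$, on $r$, and on fixed numbers $\theta_0,\theta_1,\theta_2<1$. The letter $L$ denotes a power of $\log N$ with an absolute exponent, which may change from line to line. We choose $C_0$ so that each of the finitely many such powers is at most $M^{1/200}$.

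An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le LB$ w.o.p. The parameters of the proof are
\begin{equation}\label{param}
p=\lceil NM^{-19/20}\rceil,\qquad K=M^{1/20},\qquad \varepsilon=\frac{Kp}N,\qquad\delta=M^{-1/5}.
\end{equation}
Since $NM^{-19/20}\ge1$, we have
\begin{equation}\label{param2}
\varepsilon\le2M^{-9/10},\qquad L\big(\varepsilon+M^{-1}+N^{-1/2}\big)\le\delta^2 .
\end{equation}

We do not distinguish between $\xi$ and $\bar\xi$, which satisfy the same assumptions. Let $y,y'$ be independent vectors with independent coordinates, each distributed as $\xi$ or $g$. For a deterministic matrix $A$ and vector $v$, we have the standard bounds (see \cite[Appendix B]{EYY})
\begin{equation}\label{HW}
y^*Ay-\Tr A\prec\|A\|_{\rm HS},\qquad y^*Ay'\prec\|A\|_{\rm HS},\qquad v^*y\prec\|v\| .
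\end{equation}
In particular, $y^*Ay\prec\Tr A$ if $A\succeq0$.

We call a random matrix \emph{admissible} if it has $N$ or $N-1$ rows, $N$ or $N-1$ columns, and independent entries, each distributed as $\xi/\sqrt N$ or $g/\sqrt N$. The next lemma follows from the net argument of \cite{LPRT,RV}. We include the proof because we need it on an arbitrary subspace.

\begin{lemma}\label{smin}
Let $Y$ be admissible, and let $V$ be a deterministic subspace of dimension at most $\theta_1N$, with $\theta_1<1$. Then w.o.p.\ $\|Y\|\le C$ and $\|Yv\|\ge c\|v\|$ for all $v\in V$.
\end{lemma}

\begin{proof}
For a fixed unit vector $u$, Bernstein's inequality gives $\Pp(\|Yu\|^2<\frac12)\le\e^{-cN}$ and $\Pp(\|Yu\|^2>t)\le\e^{-ctN}$ for $t\ge2$. A net of the sphere yields $\|Y\|\le C_1$ w.o.p. The unit vectors with at most $\alpha N$ non-zero coordinates have a net of any fixed mesh with $\e^{O(\alpha\log(1/\alpha))N}$ points. Hence there are $\alpha,\rho>0$ such that, w.o.p., $\|Yv\|\ge\frac14$ for every unit vector $v$ within distance $\rho$ of a vector with at most $\alpha N$ non-zero coordinates.

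For any other unit vector $v$, the coordinates of modulus at most $(\alpha N)^{-1/2}$ have total norm at least $\rho$. Condition on the columns of $Y$ that correspond to the remaining coordinates. The Berry-Esseen theorem gives $\Pp(\sqrt N|(Yv)_i|\le\eta)\le C\eta^\beta$ for fixed $\eta>0$ and large $N$. Take $\theta_2\in(\theta_1,1)$. If $\|Yv\|\le\eta$, then at least $\theta_2N$ coordinates of $Yv$ are bounded by $C\eta/\sqrt N$. Thus $\Pp(\|Yv\|\le\eta)\le(C\eta)^{\beta\theta_2N}$. The set of such vectors in $V$ contains a net of mesh $\eta/(2C_1)$ with at most $(C/\eta)^{\beta\theta_1N}$ points. A union bound with $\eta$ small completes the proof.
\end{proof}

We next prove a quantitative form of the triangle law of \cite{Newman,IN,HJ}.

\begin{proposition}\label{global}
Let $\theta_1<1$, and consider a product of $m$ independent admissible $N\times N$ matrices, with $M-2\le m\le M$. Its counting function satisfies, w.o.p.,
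\[
n(E)=N\theta(E)+O(N\delta)\qquad\text{for all }E\ge M\log(1-\theta_1).
\]
\end{proposition}

\begin{proof}
Call the product $P=Y_m\cdots Y_1$. Fix $\theta_2\in(\theta_1,1)$. For $k\le\theta_2N$, put $\sigma_k=x_1+\dots+x_k$ and $\pi_k=\prod_{j=0}^{k-1}(1-j/N)$.

By the Cauchy-Binet formula and independence of the rows, $\E\det(A^*Y_t^*Y_tA)=\pi_k\det(A^*A)$ for every deterministic $N\times k$ matrix $A$. Since $\e^{\sigma_k}$ is at most the sum of the principal $k\times k$ minors of $P^*P$, we get $\E\,\e^{\sigma_k}\le2^N\pi_k^m$. By Markov's inequality, $\sigma_k\le m\log\pi_k+2N$ w.o.p.

For the lower bound, let $V_0$ be an $N\times k$ matrix with orthonormal columns, and let $V_t$ be obtained by orthonormalizing the columns of $Y_tV_{t-1}$. Then
\[
\sigma_k\ge\log\det(V_0^*P^*PV_0)=\sum_{t=1}^m\log\det(V_{t-1}^*Y_t^*Y_tV_{t-1}).
\]
In one term, condition on $V=V_{t-1}$ and replace the rows of $Y_t$ one by one with independent Gaussian rows. Let $Y_-$ be the current matrix without the row being replaced, and let $H=V(V^*Y_-^*Y_-V)^{-1}V^*$. The logarithm changes by $\log(1+y'^*Hy'/N)-\log(1+y^*Hy/N)$. This is $O_\prec(N^{-1/2})$, by Lemma \ref{smin} and \eqref{HW}. For a Gaussian matrix, the determinant is a product of variables $\chi^2_{\beta(N-j)}/(\beta N)$ with $0\le j<k$. Each term of the sum therefore equals $\log\pi_k+O_\prec(\sqrt N)$.

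Using \eqref{param2}, we conclude that w.o.p.
\[
\sigma_k=MN\int_0^{k/N}\log(1-s)\,\dd s+O(MN\delta^2),\qquad k\le\theta_2N .
\]
With $j=\lceil N\delta\rceil$, we have $(\sigma_{k+j}-\sigma_k)/j\le x_k\le(\sigma_k-\sigma_{k-j})/j$. Hence $x_k=M\log(1-k/N)+O(M\delta)$ for $j\le k\le\theta_2N-j$, which gives the result.
\end{proof}

\section{Fermi statistics and Gaussian products}\label{sec:fermi}

\subsection{The statistics}

Let $S\succeq0$ have eigenvalues $s_a=\e^{x_a}$. For $z\notin[0,\infty)$, define
\[
k_z(s)=\frac s{s-z},\qquad \N(z)=\Tr k_z(S).
\]
To an energy $E$, we attach the number $\lambda=\e^E$ and the arc
\[
\mathcal C_\lambda=\{z:|z|=\lambda,\ \varphi(z)\ge1/p\},\qquad \varphi(z)=|\arg z|\in[0,\pi].
\]
A dot denotes the rescaled derivative $\dot f(z)=\varphi(z)\,z\,f'(z)$.

We use two statistics. The first is a counting function smoothed by a Fermi factor:
\begin{equation}\label{fermi}
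\Y(E)=\sum_a\frac1{1+\e^{-p(x_a-E)}}=\frac1p\sum_{z^p=-\lambda^p}\N(z).
\end{equation}
The second equality is a partial fraction expansion. The other statistic controls the density of points near $E$:
\begin{equation}\label{defT}
T(E)=\sum_aw(s_a),\qquad w(s)=\sum_{1\le2^l\le p}\Im k_{z_l}(s),\qquad z_l=\lambda\e^{\ii2^{-l}} .
\end{equation}

Put $d=|s-\lambda|/\sqrt{s\lambda}$. For $z\in\mathcal C_\lambda$, we have $|s-z|^2\asymp s\lambda(d^2+\varphi(z)^2)$. Hence $\Im k_{z_l}\asymp2^{-l}/(d^2+4^{-l})$ and $w\asymp\big((d+1/p)(1+d)\big)^{-1}$. It follows that, for $z\in\mathcal C_\lambda$,
\begin{equation}\label{wbounds}
|k_z(s)-k_{-\lambda}(s)|+|\dot k_z(s)|\le Cw(s),\qquad w(s)\le\frac{Cp\,s\lambda}{(s+\lambda)^2},\qquad\int_0^\infty|w'(s)|\,\dd s\le Cp .
\end{equation}
The last bound holds because $\Im k_{z_l}$ is unimodal, with height $O(2^l)$. If $S=AA^*$, a rank one change of $A$ changes the counting function by at most one. It therefore changes $T(E)$ by at most $Cp$.

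\medskip

For a matrix $A$ with $N$ columns and an $N\times N$ matrix $\Sigma\succeq0$, define
\[
H_{A,\Sigma}(z)=\Sigma^{1/2}\big(\Sigma^{1/2}A^*A\Sigma^{1/2}-z\big)^{-1}\Sigma^{1/2}.
\]
This is continuous in $(A,\Sigma)$, and it equals $(A^*A-z\Sigma^{-1})^{-1}$ when $\Sigma$ is invertible. We may therefore assume invertibility when checking identities and inequalities. Note that $AH_{A,\Sigma}(z)A^*=k_z(A\Sigma A^*)$.

Let $Y$ have $i$-th row $y^*/\sqrt N$, and let $Y_-$ be $Y$ without this row. Put $S=Y\Sigma Y^*$, and mark quantities built from $Y_-\Sigma Y_-^*$ with the subscript $-$. The rank one update formulas give
\begin{equation}\label{row}
\frac{\det(1-S/z)}{\det(1-S_-/z)}=1+q(z),\qquad k_z(S)_{ii}=\frac{q(z)}{1+q(z)},\qquad \N(z)=\N_-(z)-\frac{zq'(z)}{1+q(z)},
\end{equation}
where $q(z)=y^*H_{Y_-,\Sigma}(z)y/N$.

\subsection{The local density of Gaussian products}

We call a square random matrix \emph{invariant} if its law is unchanged under left and right multiplication by orthogonal ($\beta=1$) or unitary ($\beta=2$) matrices. The following fact is classical.

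\begin{lemma}\label{commute}
If $\Gamma$ is invariant and independent of $A$, then the singular values of $\Gamma A$ and of $A\Gamma$ have the same law.
\end{lemma}

\begin{proof}
Let $D$ and $D'$ be the diagonal matrices of singular values of $\Gamma$ and $A$, and let $U$ be an independent Haar matrix. The two laws are those of the singular values of $DUD'$ and of $D'UD=(DU^*D')^*$.
\end{proof}

\begin{proposition}\label{density}
For the Gaussian product and every $E\in\mathbb R$, we have $\Pp(T(E)>Kp)\le C/K$.
\end{proposition}

\begin{proof}
We show that adding a row to every factor moves at most one point across a given level on average, while each added row moves about $T/N$ points.

For $0\le t\le M$, define \emph{model $t$} as follows. Start from $\mathbf s=(1,\dots,1)\in\mathbb R^N$. Replace $\mathbf s$ by the $N$ largest eigenvalues of $G\operatorname{diag}(\mathbf s)G^*$, and repeat this $M$ times with independent Gaussian matrices $G$. These have $N$ columns and entries $g/\sqrt N$. They have $N+1$ rows in the first $t$ steps, and $N$ rows in the others. Model $0$ is the Gaussian product. Each step amounts to multiplication by an invariant $N\times N$ matrix with the singular values of $G$. By Lemma \ref{commute}, model $t$ can thus also be obtained from model $t-1$ by adding a row in the \emph{last} step.

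Let $n_t(s)$ be the number of eigenvalues of model $t$ that exceed $s$, and let $T_t$ be its statistic \eqref{defT}. Each step is monotone in $\mathbf s$, and an added row increases the eigenvalues. So the models can be coupled in such a way that $n_0\le n_t\le n_M$. We claim that
\begin{equation}\label{onepoint}
\E n_M(s)-\E n_0(s)\le1 .
\end{equation}
To see this, let $R_1,\dots,R_M$ be independent upper triangular matrices of size $N+1$, with independent entries, distributed as $g/\sqrt N$ above the diagonal and as $\chi_{\beta(N+2-j)}/\sqrt{\beta N}$ in position $(j,j)$. Their upper left $N\times N$ blocks are the triangular factors of $(N+1)\times N$ Gaussian matrices. Their lower right blocks are those of $N\times N$ Gaussian matrices. The corresponding blocks of $R=R_M\cdots R_1$ therefore realize model $M$ and model $0$. Up to a zero row or column, they are obtained from $R$ by deleting the last column and the first row, respectively. The singular values of both blocks interlace with those of $R$, and \eqref{onepoint} follows.

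Let $q_t$ be the quadratic form in \eqref{row} for the row which turns model $t-1$ into model $t$. For $\Im z>0$, the function $s\mapsto\arg(s-z)$ is increasing, with values in $(-\pi,0)$. By \eqref{row} and interlacing, the added row increases $\sum_a\arg(s_a-z)$ by $\arg(1+q_t(z))\in[0,\pi)$. Summing over $t$ and using \eqref{onepoint}, we find
\begin{equation}\label{argsum}
\sum_{t=1}^M\E\arg(1+q_t(z))\le\pi .
\end{equation}

After the row has been added, the matrix $S$ has size $N+1$, and its law is invariant under conjugation. Its eigenvalues are $s_0=0$ and those of model $t$. By \eqref{row}, $1/(1+q_t(z))$ is a positive multiple of $\sum_{a=0}^N|g_a|^2(1-k_z(s_a))$, where the $g_a$ are independent copies of $g$, independent of the $s_a$. Since $|1-k_z|\le1+Cw$, and an angle in $[0,\pi)$ is at least its sine,
\[
\sum_l\arg(1+q_t(z_l))\ge\frac{\sum_a|g_a|^2w(s_a)}{\sum_a|g_a|^2+C\sum_a|g_a|^2w(s_a)} .
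\]
Given the $s_a$, the Paley-Zygmund and Markov inequalities show that, with probability at least $c$, the numerator is at least $T_t/2$ while $\sum_a|g_a|^2\le CN$. The right hand side thus has expectation at least $c\,\E\min(1,T_t/N)$. By \eqref{argsum}, there is a $t$ with $\E\min(N,T_t)\le CN(\log N)/M\le Cp$.

In the monotone coupling, \eqref{onepoint} and \eqref{wbounds} give $\E|T_t-T_0|\le Cp$. Hence $\E\min(N,T_0)\le Cp$. As $Kp<N$, Markov's inequality completes the proof.
\end{proof}

\section{Delocalization}\label{sec:deloc}

In this section, $E\ge M\log(1-\theta_1)$ for a fixed $\theta_1<1$, and we set $\lambda=\e^E$ and $\lambda_*=\lambda N^{-10}$. We first show that one positive matrix controls the resolvent on the whole arc $\mathcal C_\lambda$.

\begin{lemma}\label{envelope}
Let $H=H_{A,\Sigma}$ satisfy $\|H(-\lambda_*)\|\le C$, and let $T$ be the statistic \eqref{defT} of $A\Sigma A^*$. Then there is a matrix $Q\succeq0$ with the following properties.
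\begin{enumerate}
\item For $z\in\mathcal C_\lambda$ and all vectors $u,v$,
\[
|u^*(H(z)-H(-\lambda))v|+|u^*\dot H(z)v|\le C(u^*Qu)^{1/2}(v^*Qv)^{1/2}.
\]
\item We have $\Tr Q\le C(T+1)$ and
\[
Q\preceq\sum_l\Im H(z_l)+CN^{-7},\qquad Q\preceq Cp\big(H(-\lambda)-H(-2\lambda)\big)+CN^{-7}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi_a$ be orthonormal eigenvectors of $\Sigma^{1/2}A^*A\Sigma^{1/2}$, with eigenvalues $s_a$. Put $\psi_a=(s_a+\lambda_*)^{-1/2}\Sigma^{1/2}\phi_a$. Then
\[
H(z)=\sum_a\frac{s_a+\lambda_*}{s_a-z}\,\psi_a\psi_a^*,\qquad\sum_a\psi_a\psi_a^*=H(-\lambda_*)\preceq C .
\]
On $\mathcal C_\lambda$, the function $\lambda_*/(s-z)$ and its dotted derivative are $O(N^{-7})$. Take $Q=\sum_a(w(s_a)+N^{-7})\psi_a\psi_a^*$. All claims follow from \eqref{defT}, \eqref{wbounds} and the Cauchy-Schwarz inequality.
\end{proof}

Now consider a product of $M$ independent admissible $N\times N$ matrices. Call the two outermost factors $Y$ and $Y'$, and the product of the others $P'$. Set
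\begin{equation}\label{setting}
S=Y\Sigma Y^*,\qquad\Sigma=Y'\Sigma'Y'^*,\qquad\Sigma'=P'P'^* .
\end{equation}
Fix a row $i$ of $Y$. Write $H=H_{Y_-,\Sigma}$ and $\tau=\Tr H(-\lambda)/N\ge0$, and let $Q$ be the matrix attached to $H$ by Lemma \ref{envelope}. The vector with all coordinates equal to one is denoted by $\one$.

\begin{proposition}\label{deloc}
There is an event $\mathcal G$ of overwhelming probability, determined by $(Y_-,\Sigma)$, with the following properties.
\begin{enumerate}
\item On $\mathcal G$, we have $\|H(-\lambda_*)\|\le C$, $\dfrac\tau{1+\tau}=\theta(E)+O(\delta)$, and $H_{jj}(-\lambda)=\tau+O(\delta)$ for all $j$.
\item On $\mathcal G\cap\{T_-(E)\le3Kp\}$, we have $Q_{jj}\le L\varepsilon$ for all $j$.
\item We have $\E[1_{\mathcal G}\,\one^*Q\one]\le CNp\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\br_j^*$ be the rows of $Y'$ and $\bc_j$ the columns of $Y_-$, and put $A=Y_-Y'=\sum_j\bc_j\br_j^*$. Then $H=Y'H_{A,\Sigma'}Y'^*$, that is,
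\[
H_{jk}=\br_j^*H_{A,\Sigma'}\br_k .
\]
Fix $j$, and write $\br=\br_j$, $\bc=\bc_j$, $B=A-\bc\br^*$ and $H_0=H_{B,\Sigma'}$. The matrices $B$ and $H_0$ are independent of $(\br,\bc)$.

\medskip\noindent\emph{Norm bounds.} Let $V$ be the spectral subspace of $\Sigma'$ for the eigenvalues above $\lambda_*$. By Proposition \ref{global}, w.o.p.\ $\dim V\le\theta_2N$ for some fixed $\theta_2<1$. Both $A$ and $B$ are products of two independent admissible matrices. Applying Lemma \ref{smin} twice, we see that w.o.p.\ they have norm at most $C$ and are bounded below by $c$ on $V$. Consequently,
\[
B^*B+\lambda_*\Sigma'^{-1}\succeq B^*B+\Pi_{V^\perp}\succeq c ,
\]
where $\Pi_{V^\perp}$ is the orthogonal projection, and likewise for $A$. So at $-\lambda_*$ the matrices $H_0$, $H_{A,\Sigma'}$ and $H$ have norm at most $C$ w.o.p. By monotonicity, the same holds at $-\lambda$ and $-2\lambda$.

\medskip\noindent\emph{The trace.} Apply \eqref{row} to every row of $Y$, at $z=-\lambda$. The matrices $H$ for two different rows are bounded and differ by a matrix of rank at most two. By \eqref{HW}, all the quadratic forms $q$ therefore equal $\tau+O_\prec(N^{-1/2})$. Summing the diagonal entries of $k_{-\lambda}(S)$ gives $\N(-\lambda)/N=\tau/(1+\tau)+O_\prec(N^{-1/2})$. On the other hand,
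\[
n(E+\log N)-1\le\N(-\lambda)\le n(E-\log N)+1 .
\]
Proposition \ref{global} now yields $\tau/(1+\tau)=\theta(E)+O(\delta)$ w.o.p. The same argument applies at $-2\lambda$. Since $\tau\le C$, we also obtain, w.o.p.,
\begin{equation}\label{tracediff}
\Tr\big(H(-\lambda)-H(-2\lambda)\big)\le CN\delta .
\end{equation}

\medskip\noindent\emph{A rank two formula.} Define
\[
\alpha_0=\br^*H_0\br,\qquad\alpha_1=\br^*H_0B^*\bc,\qquad\alpha_2=\bc^*BH_0\br,\qquad\alpha_3=\bc^*(1-BH_0B^*)\bc .
\]
Given $v$, let $u=H_{A,\Sigma'}v$. Expanding $A^*A$, we get $u=H_0v-(\bc^*Au)H_0\br-(\br^*u)H_0B^*\bc$. Multiplying by $\br^*$ and by $\bc^*B$ gives
\[
(1+\alpha_1)\,\br^*u=\br^*H_0v-\alpha_0\,\bc^*Au,\qquad(1+\alpha_2)\,\bc^*Au=\bc^*BH_0v+\alpha_3\,\br^*u .
\]
Hence, with $\mathcal D=(1+\alpha_1)(1+\alpha_2)+\alpha_0\alpha_3$, and whenever $\mathcal D\ne0$,
\begin{equation}\label{ranktwo}
\br^*H_{A,\Sigma'}v=\frac{(1+\alpha_2)\,\br^*H_0v-\alpha_0\,\bc^*BH_0v}{\mathcal D},\qquad H_{jj}=\frac{\alpha_0}{\mathcal D}.
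\end{equation}

\medskip\noindent\emph{Part 1.} Take $z=-\lambda$, and put $\bar\alpha_0=\Tr H_0/N$ and $\bar\alpha_3=\Tr(1-BH_0B^*)/N$. Both are non-negative and bounded. By \eqref{HW},
\begin{equation}\label{alphas}
|\alpha_0-\bar\alpha_0|+|\alpha_1|+|\alpha_2|+|\alpha_3-\bar\alpha_3|\prec N^{-1/2}.
\end{equation}
In particular, $\mathcal D\ge\frac12$ w.o.p. Since $A-B$ has rank at most one, $\bar\alpha_0$ and $\bar\alpha_3$ differ by $O(1/N)$ from the analogous quantities for $A$, which do not depend on $j$. By \eqref{ranktwo}, all entries $H_{jj}(-\lambda)$ agree up to $O_\prec(N^{-1/2})$. Their average is $\tau$, which completes part 1.

\medskip\noindent\emph{Part 2.} Let $Q_0$ be attached to $H_0$ by Lemma \ref{envelope}. The statistic $T$ of $B\Sigma'B^*$ is at most $T_-+Cp$. So if $T_-\le3Kp$, then $\Tr Q_0\le CN\varepsilon$. By \eqref{HW}, $\br^*Q_0\br$ and $\bc^*BQ_0B^*\bc$ are both $O_\prec(\Tr Q_0/N)$. Lemma \ref{envelope} shows that each of $\alpha_0,\dots,\alpha_3$ then changes by $O_\prec(\varepsilon)$ when $-\lambda$ is replaced by $z\in\mathcal C_\lambda$. By \eqref{ranktwo}, so does $H_{jj}$. As $H_{jj}(-\lambda)$ is real, $\Im H_{jj}(z_l)\prec\varepsilon$ for every $l$. Part 2 of Lemma \ref{envelope} gives $Q_{jj}\prec\varepsilon$.

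We let $\mathcal G$ be the event on which the conclusions of parts 1 and 2 and \eqref{tracediff} hold.

\medskip\noindent\emph{Part 3.} Take $z=-\lambda$ and $v=\sum_{k\ne j}\br_k$. This vector is independent of $(\br,\bc)$, and $\|v\|\le C\sqrt N$ w.o.p. Hence $\br^*H_0v$ and $\bc^*BH_0v$ are $O_\prec(1)$. By \eqref{ranktwo} and \eqref{alphas},
\[
\sum_{k\ne j}H_{jk}=1_{\mathcal G_j}\frac{\br^*H_0v-\bar\alpha_0\,\bc^*BH_0v}{1+\bar\alpha_0\bar\alpha_3}+O_\prec(N^{-1/2}).
\]
Here $\mathcal G_j$ is the event that $\|H_0\|$, $\|B\|$ and $\|v\|/\sqrt N$ are at most $C$; it is independent of $(\br,\bc)$. The first term on the right has mean zero and bounded variance. On $\mathcal G$, the left hand side is at most $C\sqrt N$. Summing over $j$, we obtain
\[
\big|\E\big[1_{\mathcal G}\big(\one^*H(-\lambda)\one-\Tr H(-\lambda)\big)\big]\big|\le L\sqrt N .
\]
The same holds at $-2\lambda$. Together with \eqref{tracediff} and the last bound of Lemma \ref{envelope}, this proves part 3.
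\end{proof}

\section{Replacement of one row}\label{sec:row}

We keep the setting \eqref{setting}. By a \emph{statistic at energy $E$}, we mean a finite sum
\begin{equation}\label{stat}
Z=\Re\sum_zc_z\,\varphi(z)\,\N(z),\qquad z\in\mathcal C_{\e^E},\qquad\sum_z|c_z|\le L .
\end{equation}
By \eqref{fermi} and \eqref{defT}, both $\Y(E)$ and $T(E)/(Kp)$ are of this form. When $E$ varies, we keep the arguments of the points $z$ and the coefficients $c_z$ fixed. Then $\partial_EZ=\sum_iD^{(i)}$, where by \eqref{row} the contribution of row $i$ is
\begin{equation}\label{defD}
D^{(i)}=\Re\sum_zc_z\,\dot k_z(S)_{ii}=\Re\sum_zc_z\frac{\dot q(z)}{(1+q(z))^2}.
\end{equation}

Let $\mathbf Z=(Z_\nu)$ consist of a bounded number of statistics, at energies $E_\nu\ge M\log(1-\theta_1)$. Let $\Phi$ be a smooth function which is bounded by $C$, together with its derivatives up to order seven. We assume that every $T(E_\nu)/(Kp)$ is one of the statistics, and that $\Phi$ vanishes when one of these coordinates is at least $2$.

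Write $\E_\xi$ and $\E_g$ for the expectation when row $i$ of $Y$ has entries $\xi/\sqrt N$ and $g/\sqrt N$, respectively. The next result says that exchanging these two rows acts like a small translation.

\begin{proposition}\label{replace}
For any numbers $\vartheta_\nu=\theta(E_\nu)+O(\delta)$, we have
\[
\E_\xi\Phi(\mathbf Z)-\E_g\Phi(\mathbf Z)=\frac\kappa N\sum_\nu\vartheta_\nu\,\E_\bullet\big[\partial_\nu\Phi(\mathbf Z)D_\nu^{(i)}\big]+O\Big(\frac{L\varepsilon\delta}N\Big),
\]
where $\E_\bullet$ is either $\E_\xi$ or $\E_g$.
\end{proposition}

\begin{proof}
Condition on $(Y_-,\Sigma)$. We have $|D_\nu^{(i)}|\le Lp$ by \eqref{wbounds}, so the complements of the events $\mathcal G$ for the energies $E_\nu$ are negligible. If $T_-(E_\nu)>3Kp$ for some $\nu$, then $T(E_\nu)>2Kp$ for every value of the row, and both expectations on the left and the one on the right vanish. We may thus assume the conclusions of parts 1 and 2 of Proposition \ref{deloc} at every $E_\nu$.

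We write $\tau$, $Q$, $\lambda$ and $c_z$ for the objects that belong to the statistic under consideration. By \eqref{row}, $\Phi(\mathbf Z)$ is the following even function of the row vector $y$:
\[
f(y)=\Phi\big(\mathbf Z_--\Delta(y)\big),\qquad\Delta_\nu(y)=\Re\sum_zc_z\frac{\dot q(z)}{1+q(z)} .
\]
Here $q=y^*Hy/N$ and $\dot q=y^*\dot Hy/N$.

\medskip\noindent\emph{Size of the derivatives.} Let $y$ have independent coordinates, each distributed as $\xi$ or $g$. By \eqref{HW},
\[
y^*Qy\prec N\varepsilon,\qquad(H(-\lambda)y)_j\prec1,\qquad q(-\lambda)-\tau\prec N^{-1/2}.
\]
These bounds persist, uniformly, when one or two coordinates are multiplied by numbers in $[0,1]$. Lemma \ref{envelope} and Proposition \ref{deloc} then give, for all $z\in\mathcal C_\lambda$,
\begin{equation}\label{sizes}
\begin{aligned}
q&=\tau+O_\prec(\delta),&\qquad(Hy)_j&\prec\delta\sqrt N,&\qquad H_{jj}&=\tau+O(\delta),\\
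\dot q&\prec\varepsilon,&(\dot Hy)_j&\prec\varepsilon\sqrt N,&|\dot H_{jk}|&\le L\varepsilon .
\end{aligned}
\end{equation}
The same bounds hold for $H^*y$ and $\dot H^*y$. Moreover, $|H_{jk}(z)|\le|H_{jk}(-\lambda)|+L\varepsilon$. Since $\|H(-\lambda)\|\le C$, this upper bound is at most $C$, and its average over $(j,k)$ is at most $C\delta$.

Consider a derivative of $f$ of order $m\in\{1,\dots,7\}$ in the variables $y_j,\bar y_j,y_k,\bar y_k$. It is a sum of products, with total coefficient at most $L$. Apart from derivatives of $\Phi$ and powers of $1/(1+q)$, each product consists of first or second derivatives of forms $q$, and of at least one \emph{dotted factor}. By this we mean a form $\dot q$ or one of its first or second derivatives. By \eqref{sizes}:
\begin{itemize}
\item every product is $O_\prec(\varepsilon N^{-m/2})$;
\item a product gains a further factor $\delta$ if it contains two dotted factors, or a first derivative of a form $q$;
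\item a product which contains a mixed derivative of a form $q$ in the coordinates $j\ne k$ gains a factor $\delta$ on average over $(j,k)$.
\end{itemize}
The events on which these bounds fail are negligible in all expectations. Indeed, $\|H(z)\|+\|\dot H(z)\|\le Cp$. Also $|1+q|\ge c/p$, because $|\arg q|\le\pi-\varphi(z)$. So all derivatives are bounded by a fixed polynomial in $N$ and $\|y\|$.

\medskip

We now exchange the coordinates of $y$ one at a time. At step $j$, the coordinates $k<j$ are distributed as $\xi$, and the coordinates $k>j$ are Gaussian. Expand $f$ in $y_j,\bar y_j$ around $y_j=0$. The terms of degree at most two have the same expectation for $\xi$ and for $g$. The remainders of order five contribute $O(L\varepsilon N^{-3/2})$ in total, which is acceptable.

\medskip\noindent\emph{Terms of degree four.} Up to $O_\prec(\varepsilon\delta N^{-2})$, only products with exactly one dotted factor and no first derivative of a form $q$ remain. Their undotted factors are $|y_j|^2H_{jj}/N$, so the dotted factor has degree $0$ or $2$ in $y_j$. These products add up to
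\[
\frac{|y_j|^4}{N^2}\sum_\nu\partial_\nu\Phi\cdot\Re\sum_zc_z\left(\frac{\dot H_{jj}H_{jj}}{(1+q)^2}-\frac{\dot q\,H_{jj}^2}{(1+q)^3}\right),
\]
where the coefficient of $|y_j|^4$ is evaluated at $y_j=0$. With the same error, we may replace $H_{jj}$ and $q$ by $\tau$, and $\partial_\nu\Phi$ by $\partial_\nu\Phi(\mathbf Z_-)$. Put $\dot\tau(z)=\Tr\dot H(z)/N=O(L\varepsilon)$. The expectation of $\dot q$ at $y_j=0$ is $\dot\tau+O(L\varepsilon/N)$. Summing over $j$, we find that the terms of degree four contribute
\begin{equation}\label{quartic}
\frac\kappa N\sum_\nu\frac{\tau}{1+\tau}\,\partial_\nu\Phi(\mathbf Z_-)\,\Re\sum_zc_z\frac{\dot\tau(z)}{(1+\tau)^2}+O\Big(\frac{L\varepsilon\delta}N\Big).
\end{equation}

\medskip\noindent\emph{Terms of degree three.} Their average vanishes when $y_j$ is Gaussian. Let $f_j$ be their average when $y_j$ is distributed as $\xi$. Since $f$ is even, $f_j$ is an odd function of the other coordinates. It therefore has mean zero when these are all Gaussian.

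To compute its actual mean, exchange the coordinates $k<j$ one at a time, and expand in $y_k,\bar y_k$ up to degree three. The remainders involve derivatives of $f$ of order seven. They contribute $O(L\varepsilon N^{2-7/2})$ after summation over $j$ and $k$. We are left with the terms of $f$ of degree three in each of $y_j$ and $y_k$, summed over $k<j$ and averaged with both coordinates distributed as $\xi$.

Up to a total error $O(L\varepsilon\delta/N)$, only products with one dotted factor remain, and their undotted factors are $|y_j|^2H_{jj}/N$ and $|y_k|^2H_{kk}/N$. By parity, the dotted factor is then $(\bar y_j\dot H_{jk}y_k+\bar y_k\dot H_{kj}y_j)/N$. Replace $H_{jj}$, $H_{kk}$, $q$ and $\partial_\nu\Phi$ as before. Since $\sum_{k<j}(\dot H_{jk}+\dot H_{kj})=\one^*\dot H\one-\Tr\dot H$, the result is
\[
-\frac{2\,\big|\E\,\xi|\xi|^2\big|^2}{N^3}\sum_\nu\partial_\nu\Phi(\mathbf Z_-)\,\frac{\tau^2}{(1+\tau)^3}\,\Re\sum_zc_z\,\one^*\dot H(z)\one+O\Big(\frac{L\varepsilon\delta}N\Big).
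\]
By Lemma \ref{envelope}, the first term is $O\big(LN^{-3}\sum_\nu\one^*Q\one\big)$. By part 3 of Proposition \ref{deloc}, its expectation over $(Y_-,\Sigma)$ is $O(Lp\delta/N^2)=O(L\varepsilon\delta/N)$.

\medskip\noindent\emph{Conclusion.} By \eqref{defD} and \eqref{sizes}, for either law of the row, the conditional expectation of $\partial_\nu\Phi(\mathbf Z)D_\nu^{(i)}$ equals
\[
\partial_\nu\Phi(\mathbf Z_-)\,\Re\sum_zc_z\frac{\dot\tau(z)}{(1+\tau)^2}+O(L\varepsilon\delta).
\]
Compare this with \eqref{quartic}, use $\tau/(1+\tau)=\vartheta_\nu+O(\delta)$, and remove the conditioning.
\end{proof}

\section{Comparison with Gaussian products}\label{sec:proof}

We now prove Theorem \ref{main}. Fix a set $\mathcal A\subset\mathbb Z^r$. Take smooth functions $\omega,\chi$ with values in $[0,1]$, such that $\omega=1$ on $[-\frac14,\frac14]$, $\omega=0$ outside $[-\frac13,\frac13]$, $\chi=1$ on $(-\infty,1]$, and $\chi=0$ on $[2,\infty)$. For $0\le v\le M$, define the moving energies
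\[
E_j(v)=E_j-\kappa\,\theta(E_j)\frac vN,\qquad E_j^\pm(v)=E_j(v)\pm\frac h2,\qquad j=1,\dots,r,
\]
and the test function
\[
F_v=\prod_{j,\pm}\chi\Big(\frac{T(E_j^\pm(v))}{Kp}\Big)\ \sum_{m\in\mathcal A}\ \prod_{j,\pm}\omega\big(\Y(E_j^\pm(v))-m_j\big).
\]
The terms of the sum have disjoint supports. So $F_v$ has the form $\Phi(\mathbf Z)$ of Section \ref{sec:row}, uniformly in $\mathcal A$. All energies are at least $M\log(1-\theta_1)$ for a fixed $\theta_1\in(\theta_0,1)$. Since $\theta$ is Lipschitz with constant $1/M$, we have $\theta(E_j^\pm(v))=\theta(E_j)+O(1/N)$.

\medskip

For $t\in\{0,\dots,M-1\}$ and $u\in[0,1]$, consider the product
\[
P_{t,u}=Y\,X_t\cdots X_1\,G_{M-t-1}\cdots G_1 .
\]
All factors are independent, and the $G_l$ are $N\times N$ matrices with independent entries $g/\sqrt N$. The rows of $Y$ are independent. Each has entries $\xi/\sqrt N$ with probability $u$, and entries $g/\sqrt N$ otherwise. By Lemma \ref{commute}, the singular values of $P_{t,0}$ and $P_{t-1,1}$ have the same law. We can therefore define a continuous function $\mathcal F$ on $[0,M]$ by
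\[
\mathcal F(t+u)=\E\,F_{t+u}(P_{t,u}).
\]
It corresponds to the Gaussian product at $0$, and to $P$ at $M$. Differentiating in $u$, we get
\[
\mathcal F'(t+u)=\sum_{i=1}^N\Big(\E_\xi\Phi(\mathbf Z)-\E_g\Phi(\mathbf Z)-\frac\kappa N\sum_\nu\vartheta_\nu\,\E\big[\partial_\nu\Phi(\mathbf Z)D^{(i)}_\nu\big]\Big).
\]
In the $i$-th term, $\E_\xi$ and $\E_g$ refer to row $i$, and $\vartheta_\nu=\theta(E_j)$ for the statistics at the energies $E_j^\pm$. Given the types of its rows, $Y$ is admissible. By Proposition \ref{replace}, each term is $O(L\varepsilon\delta/N)$. Hence
\begin{equation}\label{compare}
|\mathcal F(M)-\mathcal F(0)|\le LM\varepsilon\delta\le LM^{-1/10}.
\end{equation}

It remains to remove the smoothing. We have $ph\ge M^{1/100}$, so $N\e^{-ph/2}\le\frac14$. For every configuration and every $E$, it follows that
\[
\Y(E+h/2)-\tfrac14\le n(E)\le\Y(E-h/2)+\tfrac14 .
\]
If the term with index $m$ in $F_M$ is non-zero, then $|n(E_j(M))-m_j|\le\frac7{12}$, so that $n(E_j(M))=m_j$ for all $j$. Thus
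\[
\mathcal F(M)\le\Pp\big((n(E_j(M)))_{j=1}^r\in\mathcal A\big).
\]
Conversely, if no point lies within distance $h$ of $E$, then $|\Y(E\pm h/2)-n(E)|\le\frac14$. With Proposition \ref{density}, this gives
\[
\mathcal F(0)\ge\Pp\big((n^G(E_j))_{j=1}^r\in\mathcal A\big)-\Pp\big(|x_a^G-E_j|\le h\text{ for some }a,j\big)-\frac CK .
\]
For large $N$, we have $C/K+LM^{-1/10}\le M^{-1/25}$. Combining the last two displays with \eqref{compare} and taking the supremum over $\mathcal A$, we obtain Theorem \ref{main}.\qed

\section{Local limits in the three regimes}\label{sec:limits}

\paragraph{Transfer of a limit.} To prove Corollary \ref{transfer}, choose $t_1<\dots<t_r$ at which the limit process almost surely has no point. The map $E\mapsto E-\kappa\theta(E)M/N$ is increasing, with slope $1+O(1/N)$. So there are energies $E_i=E_N+\ell_N(t_i+o(1))$ which it sends to
\[
E_N-\kappa\,\theta(E_N)\tfrac MN+\ell_Nt_i .
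\]
As $\ell_N\ll M$, Theorem \ref{main} applies to them with a slightly larger $\theta_0$. As $h\ll\ell_N$, its error bound tends to zero. The numbers of rescaled points in the intervals $(t_i,t_{i+1}]$ therefore have the same joint limit as in the Gaussian case. This proves the corollary.

\paragraph{The complex Gaussian edge.} For $\xi=g$ and $\beta=2$, the three statements of Corollary \ref{edge} are results of Liu, Wang and Wang \cite{LWW}, rewritten for entries of variance $1/N$. In each case, they also prove locally uniform convergence of the correlation functions on the scale of the statement. These scales are
\[
\ell_N\asymp(M/N)^{2/3},\qquad\ell_N=1,\qquad\ell_N=\sqrt{M/N}.
\]

\paragraph{General entries.} In all three cases, $h\ll\ell_N$; in the third, $h/\ell_N=M^{23/50}N^{-1/2}\to0$ because $M\le N^{21/20}$. For energies $E$ within $O(\ell_N)$ of the centering, the last probability in Theorem \ref{main} thus tends to zero. At such energies, $\theta(E)=O(1/N)$, so the shift is $O(M/N^2)=o(\ell_N)$. Part 2 of Corollary \ref{edge} now follows from Corollary \ref{transfer}. Parts 1 and 3 follow from Theorem \ref{main} with $r=1$, since $\{x_1\le E\}=\{n(E)=0\}$ and the limit distributions are continuous.

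\end{document}
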